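\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\I}{\mathrm{i}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\err}{err}

\title{The Ginzburg-Weinstein linearization arising from the nonabelian Hodge correspondence}
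\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact connected Lie group $K$, this paper proves that the monodromy data of Hitchin's equation on the half plane, with a Higgs field of Poincar\'e rank $1$, define a one-parameter family of Poisson diffeomorphisms from $\fk^*$ to the dual Poisson Lie group $K^*$. One endpoint of the family is Boalch's Stokes map. For $K=\U(n)$, the midpoint converges at the caterpillar point to the Alekseev-Meinrenken diffeomorphism, without any regularization or phase correction. The caterpillar asymptotics of the whole family are computed in closed form, in every rank.
\end{abstract}

\section{Introduction and the main results}

Let $K\subset\U(N)$ be a compact connected Lie group with complexification $G$, and put $\fp=\I\fk$, $P=\exp\fp$. Let us fix a maximal abelian subspace $\fa\subset\fp$ and a closed Weyl chamber $\fa_+$. The dual Poisson Lie group $K^*$ is the Iwasawa subgroup $B\subset G$ generated by $\exp\fa$ and the positive root subgroups. We identify it with $P$ by $S\mapsto W=SS^\dagger$. The Poisson structures on $\fp\cong\fk^*$ and $P\cong K^*$ are characterized by (see \cite{Lu,AMW})
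\begin{equation}\label{poisson}
\pi^\sharp\big(\im\tr(\eta\,dA)\big)=[\eta,A],\qquad
\pi^\sharp\big(2\im\tr(\xi\,dS\,S^{-1})\big)=[\xi,W],\qquad \xi,\eta\in\fk .
\end{equation}
For $K=\U(n)$ we have $\fp=\Herm(n)$ and $P=\Herm^+(n)$. In this case we take $\fa_+=\{\diag(u_1,\dots,u_n)\mid u_1\le\dots\le u_n\}$, so that $B$ is lower triangular.

Ginzburg and Weinstein \cite{GW} proved that $\fk^*$ and $K^*$ are Poisson diffeomorphic. Such diffeomorphisms were later obtained from Moser's method \cite{A}, from the Stokes phenomenon \cite{B1,B2} and from the Gelfand-Tsetlin systems \cite{AM}, and formal ones from quasi-Hopf algebras \cite{EEM}. In this paper we show that the nonabelian Hodge correspondence also gives such diffeomorphisms, and that the constructions of Boalch and of Alekseev-Meinrenken are two of its limits. Let us recall these two constructions.

Denote by $A^{(k)}$ the upper left $k\times k$ corner of $A\in\Herm(n)$, and by $\lambda^{(k)}_1\le\dots\le\lambda^{(k)}_k$ its eigenvalues. Let $\Herm_0(n)$ be the set where the eigenvalues of consecutive corners interlace strictly, and let $\Sym_0(n)$ be its subset of real matrices. An element of the Thimm torus $T(k)$ acts on $A\in\Herm_0(n)$ through conjugation by the matrix in $\U(k)\subset\U(n)$ that multiplies the eigenlines of $A^{(k)}$ by the given phases.

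\begin{thm}\cite{AM}\label{thmAM}
There is a unique continuous map $\Gamma_{AM}\colon\Herm(n)\to\Herm^+(n)$ such that
\begin{itemize}
\item[(a)] the eigenvalues of $\Gamma_{AM}(A)^{(k)}$ are $e^{\lambda^{(k)}_i}$ for all $k$;
\item[(b)] $\Gamma_{AM}$ commutes with the Thimm actions on $\Herm_0(n)$;
\item[(c)] $\Gamma_{AM}$ maps each connected component of $\Sym_0(n)$ into itself.
\end{itemize}
It is a Poisson diffeomorphism.
\end{thm}

For $u,A\in\fp$, let us put
\[\varphi(z)=u+\frac{A}{2\pi z},\]
and denote by $[A]$ the orthogonal projection of $A$ to the centralizer of $u$.

\begin{thm}\cite{B1,B2}
Let $u\in\fa_+$ be regular, and let $C(u,A)\in K$ be the connection matrix of $dF/dz=\I\varphi F$ from $0$ to $+\infty$. Then $\nu(u)\colon A\mapsto C(u,A)e^AC(u,A)^{-1}$ is a Poisson diffeomorphism from $\fp$ to $P$.
\end{thm}

Xu \cite{X2}, building on \cite{X1}, compared the two maps near the caterpillar point, that is, as
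\begin{equation}\label{cat}
\eps=\max_{2\le k\le n-1}\frac{u_k-u_{k-1}}{u_{k+1}-u_k}\longrightarrow0 .
\end{equation}
He found that $\nu(u)$ is asymptotic to $\Gamma_{AM}$ composed with a Thimm rotation. The angles of the rotation consist of divergent logarithms and arguments of gamma functions. Thus $\Gamma_{AM}$ itself is not a limit of the Stokes maps, and one may ask which geometric problem it solves.

Our answer replaces the linear system by Hitchin's equation \cite{H}. Write $z=x+\I y=re^{\I\theta}$, and let $\HH=\{y\ge0\}\setminus\{0\}$. For $\tau\in[-1,1]$, let us consider the Dirichlet problem for $h\colon\HH\to P$,
\begin{equation}\label{hitchin}
\partial_{\bar z}(h^{-1}\partial_zh)=\kappa\,[\varphi,\varphi^*],\qquad h|_{y=0}=1,\qquad\text{where }\ \varphi^*=h^{-1}\varphi^\dagger h,\quad \kappa=\frac{1-\tau^2}{4}.
\end{equation}
We will see that it has a unique solution with $h$ and $h^{-1}$ bounded. The equation is the compatibility condition of the system
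\begin{equation}\label{flat}
\partial_zF=\Big(-h^{-1}\partial_zh+\I\,\frac{1+\tau}2\,\varphi\Big)F,\qquad
\partial_{\bar z}F=-\I\,\frac{1-\tau}2\,\varphi^*F .
\end{equation}
Let $F_0$ be the solution with $F_0(x)x^{-\I\tau A/2\pi}\to1$ as $x\to0+$. We define
\begin{equation}\label{defC}
C_\tau(u,A)=\lim_{x\to+\infty}e^{-\I\tau ux}x^{-\I\tau[A]/2\pi}F_0(x)\in K,\qquad
\nu_\tau(u,A)=C_\tau(u,A)\,e^A\,C_\tau(u,A)^{-1}.
\end{equation}
For $\tau=1$ we have $h=1$, so $\nu_1(u)=\nu(u)$. For $\tau=0$, the system \eqref{flat} is the flat connection that the nonabelian Hodge correspondence attaches to the Higgs field $-\frac\I2\varphi\,dz$. In that case $(F^\dagger hF)^{-1}$, with $F=F_0C_0^{-1}$, is a harmonic map from the half plane to $P\cong G/K$. It equals $1$ on the positive axis and $\nu_0(u,A)$ on the negative axis. The other values of $\tau$ come from the real twistor parameters $\zeta=\sqrt{(1-\tau)/(1+\tau)}$, and $\tau\to1$ is the conformal limit of Gaiotto \cite{Ga}.

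\begin{thm}\label{main1}
Let $u\in\fa_+$ be regular. For every $\tau\in(-1,1)$, the map $\nu_\tau(u)\colon\fp\to P$ is a real analytic Poisson diffeomorphism. The value $\nu_\tau(u,A)$ is continuous in $(\tau,A)\in[-1,1]\times\fp$. If $\varsigma$ is an antiholomorphic automorphism of $G$ that preserves $K$ and fixes $u$, then $\varsigma\circ\nu_\tau(u)=\nu_{-\tau}(u)\circ\varsigma$.
\end{thm}

In particular, the midpoint $\nu_0(u)$ commutes with complex conjugation, as $\Gamma_{AM}$ does. Let us now degenerate $u$. A \emph{chain} is a tuple $\bu=(u^1,\dots,u^m)$ of elements of $\fa_+$ whose sum is regular. Let $\fl_j\subset\mathfrak g$ be the common centralizer of $u^1,\dots,u^j$, and let $A_j$ be the projection of $A$ to $\fl_j$, with $\fl_0=\mathfrak g$ and $A_0=A$. Put
\[C_\tau(\bu,A)=C_\tau(u^m,A_{m-1})\cdots C_\tau(u^2,A_1)\,C_\tau(u^1,A_0),\qquad \nu_\tau(\bu,A)=\Ad_{C_\tau(\bu,A)}e^A .\]
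Denote by $E_k$ the $k$-th diagonal matrix unit.

\begin{thm}\label{main2}
For every chain $\bu$ and every $\tau\in(-1,1)$, the map $\nu_\tau(\bu)\colon\fp\to P$ is a real analytic Poisson diffeomorphism. If $\ell_j>0$ and $\eps=\max_j\ell_{j+1}/\ell_j\to0$, then, locally uniformly in $A$,
\[\nu_0\Big(\sum_j\ell_ju^j,A\Big)=\nu_0(\bu,A)+O(\eps^{1/6}).\]
For $K=\U(n)$ and $\bu=(E_n,\,E_{n-1}+E_n,\,\dots,\,E_2+\dots+E_n)$, we have $\nu_0(\bu)=\Gamma_{AM}$. Hence in the limit \eqref{cat},
\[\nu_0(u,A)=\Gamma_{AM}(A)+O(\eps^{1/6}).\]
\end{thm}

Thus $\Gamma_{AM}$ is the nonabelian Hodge correspondence at the caterpillar point. For a general $K$, each ordering of the fundamental coweights is a chain, and gives an analog of $\Gamma_{AM}$ that involves no continuous parameter.

For $\U(n)$, the factors of $C_\tau(\bu,A)$ can be evaluated for all $\tau$, although we have no formula for $h$. Let $\vartheta_\tau$ be the odd function given for $x>0$ by
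\begin{equation}\label{theta}
\vartheta_\tau(x)=\frac{\tau x}{2\pi}\Big(\log\frac{x}{2\pi}-1\Big)+\frac{\arcsin\tau}{2}+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\infty}^{\infty}\log\Big(1-e^{-x\sqrt{p^2+1-\tau^2}}\Big)\frac{dp}{\tau-p}.
\end{equation}
Then $\vartheta_0=0$ by parity, and $\vartheta_1(x)=\arg\Gamma(1+\frac{\I x}{2\pi})$ by Binet's formula.

\begin{thm}\label{main3}
Let $\tau\in[-1,1]$, and assume that the eigenvalues of $A\in\Herm(n)$ and $A^{(n-1)}$ interlace strictly. Put $f(t)=\tr\vartheta_\tau(t-A)-\tr\vartheta_\tau(t-A^{(n-1)})$. Then
\begin{equation}\label{explicit}
C_\tau(E_n,A)=\big(e^{-\I f(A^{(n-1)})}\oplus1\big)\cdot C_0(E_n,A)\cdot e^{\I f(A)}.
\end{equation}
The matrix $C_0(E_n,A)$ is $\U(n-1)$-equivariant in $A$. If $A^{(n-1)}$ is diagonal and $A_{in}>0$ for $i<n$, it equals $V_WV_A^{-1}$. Here $W$ is the unique real symmetric matrix with $W^{(n-1)}=e^{A^{(n-1)}}$, $W_{in}>0$ and the spectrum of $e^A$. The columns of $V_A$ and $V_W$ are the ordered unit eigenvectors of $A$ and $W$ with positive last coordinate.
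\end{thm}

\begin{cor}\label{main4}
Let $\tau\in[-1,1]$ and $A\in\Herm_0(n)$. Put $f_1=0$ and, for $k\ge2$,
\[f_k(t)=\tr\vartheta_\tau(t-A^{(k)})-\tr\vartheta_\tau(t-A^{(k-1)})-\frac{\tau}{2\pi}(t-A_{kk})\log(u_k-u_{k-1}).\]
Let $\mathcal X_\tau(u,A)$ be the image of $A$ under the Thimm rotation with the angles $(f_k-f_{k+1})(\lambda_i^{(k)})$, $1\le i\le k\le n-1$. Then in the limit \eqref{cat},
\[\nu_\tau(u,A)=\Gamma_{AM}\big(\mathcal X_\tau(u,A)\big)+O(\eps^{1/6}).\]
\end{cor}

At $\tau=1$ these are the gamma function phases of \cite{X1,X2}, where the sharper remainder $O(\eps)$ is obtained. At $\tau=0$ the rotation is trivial.

Let us comment on the earlier work. Wild nonabelian Hodge theory on curves, with fixed residues, is developed in \cite{BB}. We need frames at both poles, and analytic dependence on a residue that may have multiple eigenvalues, so we give a direct treatment. Alekseev, Neitzke, Xu and Zhou \cite{ANXZ} proposed to regard the matrices $A$ as a real locus in a moduli space of framed wild Higgs bundles. The integral in \eqref{theta} is of the type that Gaiotto, Moore and Neitzke \cite{GMN} found for the twistor coordinates of the Ooguri-Vafa space. Tulli \cite{T} identified those coordinates with the Stokes data of certain harmonic bundles of rank two, and Nackan \cite{N} compared the corresponding symplectic forms. Theorem \ref{main3} is a formula of this kind in every rank, on the Hermitian locus. It is proved by another method, the dispersion relation of scattering theory (see e.g., \cite{FT}). A related conformal limit appears in \cite{FGS}. The parameter $\tau$ is reminiscent of the family of associators of Rossi and Willwacher \cite{RW}, but we claim no relation to it.

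\vspace{2mm}
The paper is organized as follows. Section \ref{sec2} solves \eqref{hitchin} and introduces the monodromy data. Section \ref{sec3} proves Theorem \ref{main1}. Section \ref{sec4} studies the degeneration of $u$ and proves Theorem \ref{main2}. Section \ref{sec5} proves Theorem \ref{main3} and Corollary \ref{main4}.

\section{Harmonic metrics and monodromy data}\label{sec2}

In Sections \ref{sec21}--\ref{sec23} we solve \eqref{hitchin}. There we take $\kappa=1$, which amounts to replacing $(u,A)$ by $\sqrt\kappa\,(u,A)$. In Section \ref{sec24} we turn to the system \eqref{flat}. All estimates are uniform for $A$ in a bounded set, and $c$ denotes various constants.

\subsection{The comparison of two metrics}\label{sec21}

A \emph{metric} is a function $h$ with values in $\Herm^+(N)$. Put
\[\mathcal H(h)=\partial_{\bar z}(h^{-1}\partial_zh)-[\varphi,\varphi^*],\]
and let $\err(h)$ be the operator norm of $\mathcal H(h)$ with respect to $h$. We use the distance $d(h,h')=\max_i|\log c_i|$, where the $c_i$ are the eigenvalues of $h^{-1}h'$. The next lemma is a variant of the inequality of Donaldson and Simpson \cite{D,S}.

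\begin{lem}\label{compare}
We have $\Delta d(h,h')\ge-4(\err(h)+\err(h'))$ in the sense of distributions.
\end{lem}
\begin{proof}
Fix $z_0$, and choose a basis with $h(z_0)=1$ and $h'(z_0)=\diag(c_i)$, where $c_1$ is the largest entry. By symmetry we may assume that $d(z_0)=\log c_1$. For a nonvanishing holomorphic vector $v$,
\[\partial_z\partial_{\bar z}\log|v|_h^2\ \ge\ \frac{|\varphi^*v|_h^2-|\varphi v|_h^2+\langle v,\mathcal H(h)v\rangle_h}{|v|_h^2},\]
with equality where $\partial_zv+h^{-1}(\partial_zh)v=0$. Choose $v$ satisfying this equation at $z_0$, with $v(z_0)$ the first basis vector. Then $\psi=\log(|v|^2_{h'}/|v|^2_h)$ satisfies $\psi\le d$ with equality at $z_0$, and at this point
\[\partial_z\partial_{\bar z}\psi\ge\sum_i\Big(|\varphi_{1i}|^2\Big(\frac{c_1}{c_i}-1\Big)+|\varphi_{i1}|^2\Big(1-\frac{c_i}{c_1}\Big)\Big)-\err(h)-\err(h').\]
The sum is nonnegative. So the inequality holds in the viscosity sense, and hence for distributions.
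\end{proof}

Our barriers are built from
\[\rho(r)=\min(r^{1/2},r^{-1/2}),\qquad\beta(\theta)=4\sqrt2\cos\Big(\frac\theta2-\frac\pi4\Big)-4 .\]
On $[0,\pi]$ the function $\beta$ is comparable to $\sin\theta$, and $\beta''+\beta/4=-1$. Therefore
\begin{equation}\label{barrier}
\Delta(\rho\beta)\le-\rho/r^2,\qquad \Delta\beta\le-1/r^2 .
\end{equation}

\subsection{The solution of the Dirichlet problem}\label{sec22}

In view of Section \ref{sec4}, we allow several scales. Fix commuting $u^1,\dots,u^m\in\fp$, and define $\fl_j$ and $A_j$ as in the introduction. Let $u=\sum\ell_ju^j$, where $\eps=\max\ell_{j+1}/\ell_j$ is small. Put
\[r_j=1/\ell_j,\qquad r_0=0,\qquad r_{m+1}=\infty,\qquad \rho_*(r)=\sum_{j=1}^m\rho(r/r_j),\qquad u_{\le j}=\sum_{i\le j}\ell_iu^i.\]
The constants below do not depend on the $\ell_j$. A fixed $u$ corresponds to $m=1$ and $\ell_1=1$.

\begin{lem}\label{gauge}
For $M$ large, there are holomorphic maps $X_j\colon\{r>Mr_j/2\}\to\fl_{j-1}$, analytic in $A$, with $X_j=O(r_j/r)$ and $X_j(\bar z)=-X_j(z)^\dagger$, such that $g_j=e^{X_1}\cdots e^{X_j}$ satisfies
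\begin{equation}\label{phij}
\varphi_j:=g_j^{-1}\varphi g_j\in\fl_j,\qquad \varphi_j=u+\frac{A_j}{2\pi z}+O\Big(\frac{r_j}{r^2}\Big).
\end{equation}
\end{lem}
\begin{proof}
We use induction, starting from $g_0=1$. The operator $\ad_{u^j}$ is invertible on the orthogonal complement $\mathfrak m$ of $\fl_j$ in $\fl_{j-1}$. By the inverse function theorem, for $v\in\fl_{j-1}$ near $u^j$ there is a unique small $X(v)\in\mathfrak m$ with $e^{-\ad X(v)}v\in\fl_j$. It is holomorphic in $v$, vanishes on $\fl_j$, and satisfies $X(v^\dagger)=-X(v)^\dagger$. Take $X_j=X(r_j(\varphi_{j-1}-u_{\le j-1}))$. To get the expansion, project $e^{-\ad X_j}\varphi_{j-1}$ to $\fl_j$ and use $[X_j,u]\in\mathfrak m$.
\end{proof}

Let $\chi$ be a cutoff function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define $g$ as the product $g_m$ with each $X_j$ replaced by $\chi(r/Mr_j)X_j$, and put $h_0=(gg^\dagger)^{-1}$. Then $g$ is $K$-valued on the real axis and $h_0(\bar z)=h_0(z)^{-1}$. On $\HH$ we have
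\begin{equation}\label{model}
\err(h_0)\le c\rho_*/r^2,\qquad d(h_0,1)\le c\rho_*\beta .
\end{equation}
Indeed, for $2Mr_j\le r\le Mr_{j+1}$ we have $\err(h_0)=\|[\varphi_j,\varphi_j^\dagger]\|$. Since $u_{\le j}$ is central in $\fl_j$, this is $O(r^{-2}(r_j/r+r/r_{j+1}))$ by \eqref{phij}. For $Mr_j\le r\le2Mr_j$ we work in the holomorphic frame $g_{j-1}$. There the metric commutes with $u_{\le j-1}$ and $\varphi_{j-1}-u_{\le j-1}=O(1/r)$, so $\err(h_0)=O(r^{-2})$. The second bound follows from $\partial_\theta X_j=O(r_j/r)$ and $h_0|_{y=0}=1$.

We use Donaldson's theorem \cite{D} (see also \cite[Section 2]{LM}): on a smoothly bounded compact domain in $\mathbb C^*$, the equation $\mathcal H(h)=0$ has a unique solution with prescribed smooth boundary values. We also use the standard fact that a sequence of solutions, with $h^{\pm1}$ locally uniformly bounded, has a subsequence converging smoothly on compact sets \cite[Section 2]{LM}.

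\begin{pro}\label{exist}
There is a unique metric $h$ on $\HH$ such that $\mathcal H(h)=0$, $h|_{y=0}=1$ and $d(h,1)$ is bounded. It is smooth on $\HH$, and
\begin{equation}\label{C0}
d(h,1)\le c\rho_*\beta,\qquad |\partial_yh(x)|\le c\rho_*(|x|)/|x|\quad\text{for real }x .
\end{equation}
\end{pro}
\begin{proof}
The distance between two such metrics is a bounded subharmonic function that vanishes on $\mathbb R\setminus\{0\}$. Hence it is zero.

For the existence, solve the equation on the annulus $R^{-1}\le r\le R$ with boundary values $h_0$. Since $\varphi(\bar z)=\varphi(z)^\dagger$, the metric $h(\bar z)^{-1}$ solves the same problem. Hence $h=1$ on the real axis. By Lemma \ref{compare}, \eqref{barrier} and \eqref{model}, the maximum principle on the upper half annulus gives $d(h,h_0)\le c\rho_*\beta$, with $c$ independent of $R$. Now let $R\to\infty$. The second bound in \eqref{C0} follows from the first one as $y\to0$.
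\end{proof}

\subsection{Asymptotics and analytic dependence}\label{sec23}

Now let $u$ be fixed, so that $m=1$ and $\rho_*=\rho$. Write $h=Q^\dagger Q$, where $Q=e^{s/2}g^{-1}$ and $s$ is Hermitian. Let $\mathcal B$ be the Banach space of Hermitian $C^1$ functions on $\HH$ that vanish on the real axis and have finite norm
\[\|s\|_{\mathcal B}=\operatorname{ess\,sup}\ \rho^{-1}\big(|s|+r|\nabla s|+r^2|\Delta s|+r^2|[u,s]|\big).\]
Let $\mathcal B'$ be the space of measurable Hermitian functions with the norm $\operatorname{ess\,sup}\rho^{-1}r^2|s|$.

\begin{lem}\label{local}
Let $s$ be a Hermitian $C^1$ function on $\HH$ with locally bounded Laplacian, such that $s|_{y=0}=0$ and $|s|\le c\rho$. Assume that as $r\to0$ and as $r\to\infty$,
\begin{equation}\label{ineq}
|\Delta s-4\ad_u^2s|\le c\big(|\nabla s|^2+|\nabla s|/r+\rho/r^2\big)+o(1)\,|[u,s]| .
\end{equation}
Then $s\in\mathcal B$.
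\end{lem}
\begin{proof}
Extend $s$ by odd reflection. On a disc with center $z_1$ and radius $\ell$,
\begin{equation}\label{linear}
\ell|\nabla s(z_1)|+\ell^2|[u,s(z_1)]|\le c\big(\sup|s|+\ell^2\sup|\Delta s-4\ad^2_us|\big),
\end{equation}
where $c$ depends only on $u$. Indeed, in an eigenbasis of $u$ the operator acts on each entry as $\Delta-\mu^2$ for some $\mu\ge0$. Comparison with the radial solution $I_0(\mu|z-z_1|)$ bounds $\ell^2\mu^2|s|$ on the half size disc by the right hand side. Then we apply the gradient estimate for $\Delta$.

Take $|z_0|$ small or large, and put $R=|z_0|/2$ and $\delta=\rho(|z_0|)$. For a constant $\Lambda$, let
\[q=\max\Big(\frac{|\nabla s|}{\Lambda\delta},\ \Big(\frac{|[u,s]|}{\Lambda\delta}\Big)^{1/2}\Big).\]
Let $T$ be the maximum of $(R-|z-z_0|)q(z)$ over $|z-z_0|\le R$, attained at $z_1$. Suppose that $T\ge2$, and put $\ell=1/q(z_1)\le R/T$. Then $q\le2/\ell$ on the disc of radius $\ell$ around $z_1$. So \eqref{ineq} and \eqref{linear} give
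\[\Lambda\le c_1\big(1+\Lambda^2\delta+\Lambda/T+o(1)\Lambda\big),\]
with $c_1$ independent of $\Lambda$ and $z_0$. For $\Lambda=4c_1$ and $\delta$ small, this forces $T\le2c_1$. Hence $q(z_0)\le c/R$, which bounds $\nabla s$ and $[u,s]$ as required. The bound for $\Delta s$ follows from \eqref{ineq}.
\end{proof}

\begin{pro}\label{analytic}
The function $s$ lies in $\mathcal B$, and $A\mapsto s\in\mathcal B$ is real analytic. The metric $h$ takes values in $P$.
\end{pro}
\begin{proof}
Put $\mathcal N(A,s)=Q\mathcal H(Q^\dagger Q)Q^{-1}$. For $r\ge2M$ this is the conjugate by $e^{s/2}$ of
\[\partial_{\bar z}(e^{-s}\partial_ze^s)-[\varphi_1,e^{-s}\varphi_1^\dagger e^s].\]
Here $\varphi_1-u=O(1/r)$ commutes with $u$, and $\ad_u$ is a derivation. Expanding in $s$, and using \eqref{model} and $|s|\le c\rho$, we see that $\mathcal N=0$ implies \eqref{ineq} at infinity, with $o(1)=O(|s|+1/r)$. Near $0$ the inequality follows from $\varphi=O(1/r)$ and \eqref{model}. Thus $s\in\mathcal B$. The same expansion shows that $\mathcal N$ is an analytic function of $A$ and $s\in\mathcal B$ with values in $\mathcal B'$.

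Let us linearize at the solution. The substitution $\delta h=Q^\dagger vQ$ defines an automorphism $\delta s\mapsto v$ of $\mathcal B$. The linearized operator is
\[Lv=\tfrac14(D_x^2+D_y^2)v-\tfrac12\big([\phi,[\phi^\dagger,v]]+[\phi^\dagger,[\phi,v]]\big),\qquad\phi=Q\varphi Q^{-1},\]
where $D$ is the Chern connection in the unitary frame. Kato's inequality gives $\Delta|v|\ge-4|Lv|$, so $L$ is injective on $\mathcal B$.

Given $v'\in\mathcal B'$, solve $Lv=v'$ with zero boundary values on larger and larger half annuli. By \eqref{barrier} we get in the limit a solution with $|v|\le4\|v'\|\rho\beta$. The connection form of $D$ is $O(\rho/r)$, and its divergence is $O(\rho/r^2)$. At infinity, $\phi-u=O(1/r)$ and $[u,\phi]=O(r^{-2})$. Hence $v$ satisfies \eqref{ineq}, and $v\in\mathcal B$. So $L\colon\mathcal B\to\mathcal B'$ is an isomorphism. The implicit function theorem and the uniqueness of $h$ give the analyticity.

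At a $P$-valued solution, the same argument applies to the spaces of $\fp$-valued functions. So the set of $A\in\fp$ for which $h$ is $P$-valued is open. It is also closed, and it contains $A=0$, where $h=1$.
\end{proof}

\subsection{Connection matrices and Stokes matrices}\label{sec24}

Let us return to a general $\tau$. On the real axis, \eqref{flat} reduces to
\begin{equation}\label{bdry}
\frac{dF}{dx}=\I\big(a(x)+\tau\varphi(x)\big)F,\qquad a=\tfrac12\partial_yh|_{y=0}\in L^1(\mathbb R,\fp).
\end{equation}
The transport of this equation lies in $K$. Near $0$ the coefficient is $\I\tau A/2\pi x$ up to an integrable term. Near infinity, after the gauge transformation $g=1+O(1/x)$, it is $\I\tau(u+[A]/2\pi x)$ up to an integrable term. Hence $F_0$ and the limit \eqref{defC} exist. We denote by $C^-_\tau(u,A)\in K$ the matrix defined in the same way along the negative axis, with $|x|$ in the powers.

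\begin{lem}\label{sym}
The matrix $C_\tau(u,A)$ is continuous in $(\tau,A)\in[-1,1]\times\fp$, and it equals $1$ if $[u,A]=0$. It is compatible with conjugation by $K$ and with direct sums, and is unchanged when a central element is added to $u$. Moreover,
\begin{gather}
C_\tau(\ell u,A)=\ell^{\I\tau[A]/2\pi}\,C_\tau(u,A)\,\ell^{-\I\tau A/2\pi}\quad\text{for }\ell>0,\label{scale}\\
C^-_\tau(u,A)=C_{-\tau}(u,-A),\qquad \varsigma\big(C_\tau(u,A)\big)=C_{-\tau}(\varsigma u,\varsigma A),\label{reflect}
\end{gather}
where $\varsigma$ is any antiholomorphic automorphism of $G$ preserving $K$.
\end{lem}
\begin{proof}
Let $h_{u,A}$ be the solution for $\kappa=1$. The solution for $\kappa>0$ is $h_{u,\sqrt\kappa A}(\sqrt\kappa z)$. By Proposition \ref{analytic}, $a\in L^1$ depends continuously on $(\tau,A)$ and tends to $0$ as $\kappa\to0$. This gives the continuity.

The other claims follow from the uniqueness of $h$, extended to $\mathbb C^*$ by $h(\bar z)=h(z)^{-1}$. The solutions for $(\ell u,A)$ and $(u,-A)$ are $h(\ell z)$ and $h(-z)$. The solution for $(\varsigma u,\varsigma A)$ is $\varsigma(h)^{-1}$, because $\gamma\mapsto(\varsigma(\gamma)^\dagger)^{-1}$ is a holomorphic automorphism of $G$ and \eqref{hitchin} is even in $\varphi$. Its boundary coefficient is $-\varsigma(a)$.
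\end{proof}

From now on until the end of Section \ref{sec3}, let $|\tau|<1$. We pass to the unitary frame, that is, we replace $F$ by $QF$. This does not change $C=C_\tau$ and $C^-=C^-_\tau$, since $Q$ is $K$-valued on the real axis and tends to $1$ at $0$ and $\infty$. The system \eqref{flat} becomes $dF=-\cA F$, where
\begin{equation}\label{unitary}
\cA=\cD-\cD^\dagger+\frac{1+\tau}2\Phi+\frac{1-\tau}2\Phi^\dagger,\qquad \cD=-(\bar\partial Q)Q^{-1},\qquad\Phi=-\I Q\varphi Q^{-1}dz .
\end{equation}
Put
\[\omega(z)=\frac{\I\tau\log r-\theta}{2\pi},\qquad E(z)=\exp\big((\I\tau x-y)u+\omega[A]\big).\]
Proposition \ref{analytic} gives
\begin{equation}\label{asym}
\cA=-A\,d\omega+O(r^{-1/2})\ \text{ at }0,\qquad \cA=-dE\,E^{-1}+O(r^{-3/2})\ \text{ at }\infty .
\end{equation}
Integrating along the real axis and along small arcs, we get
\begin{equation}\label{F0}
F_0=(1+O(r^{1/2}))e^{\omega A}\ \text{ at }0,\qquad
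\lim_{x\to+\infty}E^{-1}F_0=C,\qquad \lim_{x\to-\infty}E^{-1}F_0=e^{[A]/2}C^-e^{-A/2}.
\end{equation}
The two limits are attained at the rate $O(|x|^{-1/2})$, and $F_0e^{A/2}$ is $K$-valued on the negative axis.

Let $N_u\subset G$ be the unipotent group whose Lie algebra is the sum of the positive eigenspaces of $\ad_u$. The next proposition is the monodromy relation.

\begin{pro}\label{stokes}
The Stokes matrix $Ce^{A/2}(C^-)^{-1}$ lies in $N_u\,e^{[A]/2}$.
\end{pro}
\begin{proof}
For $|x|$ large, we construct a solution $F^x=YE$ on the vertical ray over $x$ by Levinson's method. On the ray the equation is $\partial_yF=(\partial_yE\,E^{-1}+\mathcal R)F$ with $\mathcal R=O(r^{-3/2})$. Let $\Pi$ be the projection of $\mathfrak{gl}_N$ to the positive eigenspaces of $\ad_u$, and consider
\[Y(y)=1+\int_0^y\Pi\,\Ad_{E(y)E(y')^{-1}}(\mathcal RY)\,dy'-\int_y^\infty(1-\Pi)\Ad_{E(y)E(y')^{-1}}(\mathcal RY)\,dy' .\]
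The first kernel decays exponentially and the second is bounded. So the right hand side is a contraction for large $|x|$, and $Y=1+O(r^{-1/2})$ uniformly in $x$. We extend $F^x$ to a solution on $\HH$.

Put $U_R=(F^{-R})^{-1}F^R$. By \eqref{asym}, the transport from $R+\I y$ to $-R+\I y$ differs by $o(1)$, as $y\to\infty$, from that of $E$. The latter is bounded with a bounded inverse. Hence $EU_RE^{-1}\to1$ along the ray over $-R$, which forces $U_R-1\in\Pi(\mathfrak{gl}_N)$. On the other hand, \eqref{F0} gives
\begin{equation}\label{UR}
(F^R)^{-1}F_0\to C,\qquad U_R\to e^{[A]/2}C^-e^{-A/2}C^{-1}\qquad\text{as }R\to\infty .
\end{equation}
The last matrix lies in $G\cap(1+\Pi(\mathfrak{gl}_N))=N_u$.
\end{proof}

We will need to differentiate these asymptotics in $A$. By Proposition \ref{analytic}, $\cA$ extends holomorphically to a complex neighbourhood of any $A\in\fp$, and \eqref{asym} remains valid there. In a small enough neighbourhood, $e^{\pm\omega A}$ and $e^{\pm\omega[A]}$ are bounded by an arbitrarily small power of $\max(r,1/r)$. So $F_0$, $Y$, $C$ and $C^-$ are holomorphic in $A$, and their remainder estimates hold with the exponent $1/4$ in place of $1/2$. By Cauchy's inequalities, \emph{these estimates also hold for the derivatives in $A$}. In particular, $C$ is real analytic on $\fp$.

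\section{The Poisson property}\label{sec3}

Section \ref{sec31} reduces the Poisson property to the vanishing of a two-form. Section \ref{sec32} derives this vanishing by computing the Atiyah-Bott form in two ways. The calculus of paths is that of \cite{AMM}, and Lemma \ref{lagr} is a version of the equivalence between ordinary and Poisson Lie moment maps \cite{A,AMW}.

\subsection{A two-form on $K\times\fp$}\label{sec31}

Let $\delta_1,\delta_2$ be commuting variations of the parameters. For a path $\gamma$ of invertible matrices, and for invertible matrices $b,b'$, put $\eta_i=\gamma^{-1}\delta_i\gamma$ and
\[w(\gamma)=\int\tr(\eta_1d\eta_2-\eta_2d\eta_1),\qquad
(b\,|\,b')=\tr\big(b^{-1}\delta_1b\ \delta_2b'\,b'^{-1}-b^{-1}\delta_2b\ \delta_1b'\,b'^{-1}\big).\]
If $b$ is constant along the path, then
\begin{equation}\label{shift}
w(\gamma b)=w(\gamma)+(\gamma_{\rm start}\,|\,b)-(\gamma_{\rm end}\,|\,b).
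\end{equation}
If $\gamma$ is $K$-valued, then $w(\gamma)$ is real.

For $(C,A)\in K\times\fp$, write $Ce^{A/2}=SC'$ with $S\in B$ and $C'\in K$. For a real constant $t$, define the two-form
\begin{equation}\label{sigma}
\sigma(C,A)=\im\Big[w\big(e^{\omega A}C^{-1};\ \omega\text{ from }\I t\text{ to }\I t-\tfrac12\big)+\big(e^{\I tA}C'^{-1}\,\big|\,S^{-1}\big)\Big].
\end{equation}
The integrand is holomorphic in $\omega$, so the choice of the path is irrelevant. The form does not depend on $t$ either. To see this, use the path $\I t\to0\to-\frac12\to\I t-\frac12$. The first segment is $K$-valued. On the third segment $e^{\omega A}C^{-1}=(e^{(\omega+1/2)A}C'^{-1})S^{-1}$, and \eqref{shift} applies.

\begin{lem}\label{lagr}
Let $C\colon\fp\to K$ be a real analytic map on whose graph $\sigma$ vanishes. Then $\nu(A)=C(A)e^AC(A)^{-1}$ is a real analytic Poisson diffeomorphism from $\fp$ to $P$.
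\end{lem}
\begin{proof}
Put $b(t)=Ce^{tA/2}$, $m_i(t)=\delta_ib\,b^{-1}$ and $n_i=\delta_iS\,S^{-1}$. Then $m_i(1)-n_i=\Ad_S(\delta_iC'\,C'^{-1})$. Hence \eqref{sigma}, with the path from $0$ to $-\frac12$, reads
\[\sigma=\im\Big[\int_0^1\tr(m_1\dot m_2-m_2\dot m_1)\,dt+\tr\big(m_1(1)n_2-m_2(1)n_1\big)\Big].\]
The subspaces $\fk$, $\Ad_S\fk$ and $\mathrm{Lie}\,B$ are isotropic for $\im\tr$. So an integration by parts gives
\begin{equation}\label{sigma2}
\sigma=2\im\Big[\tr(m_1(1)n_2)-\int_0^1\tr(\dot m_1m_2)\,dt\Big],\qquad \dot m_1=\tfrac12\Ad_b\,\delta_1A .
\end{equation}
For $\xi,\eta\in\fk$, consider the tangent vectors $v_\xi=(\xi C,0)$ and $v'_\eta=(-C\eta,[\eta,A])$. They span the kernels of the submersions $A$ and $S$ respectively. For $v_\xi$ we have $m=\xi$, and for $v'_\eta$ we have $m=-\Ad_b\eta$ and $n=0$. Thus
\begin{equation}\label{moment}
\sigma(v_\xi,\cdot)=2\im\tr(\xi\,dS\,S^{-1}),\qquad \sigma(v'_\eta,\cdot)=-\im\tr(\eta\,dA).
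\end{equation}
By the second formula, a vector in the kernel of $\sigma$ is some $v_\xi$, and by the first formula it is zero. So $\sigma$ is nondegenerate and the graph is Lagrangian.

Note that $\nu=SS^\dagger$ on the graph. If $v'_\eta$ is tangent to the graph, then \eqref{moment} gives $\eta=0$. Hence $\nu$ is a local diffeomorphism. It is proper, since $\nu(A)$ is conjugate to $e^A$. As $P$ is simply connected, $\nu$ is a diffeomorphism.

Finally, suppose that at some point $\nu$ pulls $2\im\tr(\xi\,dS\,S^{-1})$ back to $\im\tr(\eta\,dA)$. By \eqref{moment}, $v_\xi+v'_\eta$ is orthogonal to the graph, hence tangent to it. This says that $d\nu([\eta,A])=[\xi,\nu(A)]$, which is the Poisson property by \eqref{poisson}.
\end{proof}

\subsection{The Atiyah-Bott form}\label{sec32}

\begin{pro}\label{AB}
Let $u\in\fa_+$, not necessarily regular, and let $K_u$ be its centralizer in $K$. As two-forms in $(k,A)\in K_u\times\fp$,
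\[\sigma\big(k\,C_\tau(u,A),A\big)=\sigma\big(k,[A]\big).\]
\end{pro}
\begin{proof}
Write $ke^{[A]/2}=S_uk'$ according to the Iwasawa decomposition of the centralizer of $u$ in $G$. Proposition \ref{stokes} gives
\[kCe^{A/2}=S\cdot k'C^-,\qquad S\in N_uS_u\subset B .\]
Consider the solution $F=F^Rk^{-1}$ on the domain
\[\Omega=\{|x|\le R,\ 0\le y\le R',\ r\ge1/R\}.\]
Below, $o(1)$ refers to letting first $R'\to\infty$ and then $R\to\infty$. For $\eta_i=F^{-1}\delta_iF$ we have $d\eta_i=-F^{-1}(\delta_i\cA)F$. Therefore
\begin{equation}\label{green}
\tr(\eta_1d\eta_2)=-\tr(\delta_1F\,F^{-1}\,\delta_2\cA),\qquad w(F|_{\partial\Omega})=2\int_\Omega\tr(\delta_1\cA\wedge\delta_2\cA).
\end{equation}
We evaluate the imaginary part of the second identity in three steps.

\vspace{2mm}\noindent
{\bf Step 1. The area integral.} Put $\Theta=\tr(\delta_1\cD\wedge\delta_2\Phi-\delta_2\cD\wedge\delta_1\Phi)$, and substitute \eqref{unitary}. The terms quadratic in $\cD-\cD^\dagger$, and those quadratic in the Higgs field, are real. The mixed terms are $\frac{1+\tau}2\Theta-\frac{1-\tau}2\overline\Theta$. Hence $\im\tr(\delta_1\cA\wedge\delta_2\cA)=\im\Theta$.

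Put $\xi_i=Q^{-1}\delta_iQ$. Then $\delta_i\cD=-\Ad_Q\bar\partial\xi_i$ and $\delta_i\Phi=-\I\Ad_Q(\delta_i\varphi+[\xi_i,\varphi])dz$. Since $\varphi$ is holomorphic,
\[\Theta=d\Xi,\qquad \Xi=\I\tr\big(\xi_1\delta_2\varphi-\xi_2\delta_1\varphi+\varphi[\xi_1,\xi_2]\big)dz .\]
On the real axis $\xi_i\in\fk$ and $\varphi\in\fp$, so $\Xi$ is real. At $0$ we have $\xi_i=O(r^{1/2})$, so $\Xi=O(r^{-1/2})$. At infinity we have $\xi_i=O(r^{-1/2})$ and $[u,\xi_i]=O(1/r)$. As $\tr(u[\xi_1,\xi_2])=\tr([u,\xi_1]\xi_2)$, we get $\Xi=O(r^{-3/2})$. It follows that
\begin{equation}\label{zero}
\im w(F|_{\partial\Omega})=o(1).
\end{equation}

\noindent
{\bf Step 2. The three outer sides.} On the right side $F=YEk^{-1}$. On the left side $F=YEk^{-1}\cdot U$, where $U=kU_Rk^{-1}$. The positive eigenspaces of $\ad_u$ are orthogonal to its kernel under the trace, and $\Ad_E$ is bounded on them. Hence
\[(YEk^{-1}\,|\,U)=O(|\delta Y|)=O(r^{-1/4}),\]
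and by \eqref{shift} we may drop the factor $U$.

Since $k$ and $[A]$ commute with $u$, the right logarithmic variation of $Ek^{-1}$ is $O(\log r)$. That of $YEk^{-1}$ differs from it by $O(r^{-1/4}\log r)$. Also $\delta\cA=-\delta[A]\,d\omega+O(r^{-3/2})$. So by \eqref{green}, dropping $Y$ changes the integrand on the vertical sides by $O(r^{-5/4}\log r)$. For fixed $R$, the top side contributes $O(\log R'/R')$, both for $F$ and for $Ek^{-1}$. The left factor $e^{(\I\tau x-y)u}$ of $E$ has no effect on $w$. Thus, with $t=\tau\log R/2\pi$, the three sides contribute
\begin{equation}\label{outer}
w\big(e^{\omega[A]}k^{-1};\ \omega\text{ from }\I t\text{ to }\I t-\tfrac12\big)+o(1).
\end{equation}

\noindent
{\bf Step 3. The lower boundary.} By \eqref{UR} and \eqref{shift}, we may replace $F$ there by $F_0(kC)^{-1}$, with an error $O(R^{-1/4}\log R)$. This solution is $K$-valued on the positive axis, which thus makes a real contribution. The small arc is traversed from $\theta=\pi$ to $\theta=0$. By \eqref{F0} it contributes
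\begin{equation}\label{inner}
-w\big(e^{\omega A}(kC)^{-1};\ \omega\text{ from }-\I t\text{ to }-\I t-\tfrac12\big)+o(1).
\end{equation}
On the negative axis the solution is $F_-S^{-1}$, where $F_-=F_0e^{A/2}(k'C^-)^{-1}$ is $K$-valued. By \eqref{shift}, the imaginary part of its contribution is that of $(F_-(-R)\,|\,S^{-1})-(F_-(-1/R)\,|\,S^{-1})$. By \eqref{F0} this expression is
\begin{equation}\label{negative}
\big(e^{\I t[A]}k'^{-1}\,\big|\,S_u^{-1}\big)-\big(e^{-\I tA}(k'C^-)^{-1}\,\big|\,S^{-1}\big)+o(1).
\end{equation}
In the first term we used that $S^{-1}\delta S\equiv S_u^{-1}\delta S_u$ modulo $\mathrm{Lie}\,N_u$.

By \eqref{sigma}, the imaginary parts of \eqref{outer}, \eqref{inner} and \eqref{negative} add up to $\sigma(k,[A])-\sigma(kC,A)+o(1)$. Now \eqref{zero} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{sec33}

Let $\bu$ be a chain. By equivariance, the factor $C_\tau(u^j,A_{j-1})$ commutes with $u^1,\dots,u^{j-1}$. So we can apply Proposition \ref{AB} successively to $u^1,\dots,u^m$, taking for $k$ the product of the remaining factors. We obtain
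\[\sigma\big(C_\tau(\bu,A),A\big)=\sigma(1,A_m).\]
Since $A_m\in\fa$, all the traces in \eqref{sigma2} are real for the pair $(1,A_m)$, and the right hand side vanishes. By Lemma \ref{lagr}, $\nu_\tau(\bu)$ is a real analytic Poisson diffeomorphism. The case $m=1$, together with Lemma \ref{sym}, is Theorem \ref{main1}. The general case is the first assertion of Theorem \ref{main2}. \qed

\section{The Alekseev-Meinrenken diffeomorphism as a limit}\label{sec4}

Section \ref{sec41} shows that the connection matrix factorizes when the scales of $u$ separate. Section \ref{sec42} identifies the limit for $\U(n)$.

\subsection{The factorization of the connection matrix}\label{sec41}

\begin{pro}\label{factor}
Fix $\tau\in[-1,1]$ and a chain $\bu$, and let $u=\sum\ell_ju^j$. As $\eps=\max\ell_{j+1}/\ell_j\to0$, we have, locally uniformly in $A$,
\[C_\tau(u,A)=C_\tau(\ell_mu^m,A_{m-1})\cdots C_\tau(\ell_1u^1,A_0)+O(\eps^{1/6}).\]
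\end{pro}
\begin{proof}
We use the notation of Section \ref{sec22}. Let $\varphi^j$, $h^j$ and $a^j$ be the Higgs field, the metric and the boundary coefficient of the pair $(\ell_ju^j,A_{j-1})$. They commute with $u_{\le j-1}$. By \eqref{phij},
\begin{equation}\label{split}
\varphi_{j-1}=u_{\le j-1}+\varphi^j+O\Big(\frac1{r_{j+1}}+\frac{r_{j-1}}{r^2}\Big).
\end{equation}
Put $x_j=\sqrt{r_jr_{j+1}}$, so that $x_0=0$ and $x_m=\infty$. We first claim that
\begin{equation}\label{L1}
\int_{x_{j-1}}^{x_j}|a-a^j|\,dx=O(\eps^{1/6}).
\end{equation}
This is trivial for $\tau=\pm1$. For $|\tau|<1$, put $\Lambda=\eps^{-2/5}$. On the half annulus $\Lambda^{-1}\le r/r_j\le\Lambda$, let us compare $h$ with
\[h'=(g_{j-1}^\dagger)^{-1}h^jg_{j-1}^{-1}.\]
On this domain $\varphi^j=O(\Lambda/r)$, and the remainder in \eqref{split} is $O(\eps\Lambda/r)$. Hence
\[\err(h')\le c\,\eps\Lambda^2/r^2=c\,\eps^{1/5}/r^2.\]
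Both metrics equal $1$ on the real axis. On the two arcs, \eqref{C0} and Lemma \ref{gauge} give $d(h,h')\le c\Lambda^{-1/2}\beta=c\,\eps^{1/5}\beta$. By Lemma \ref{compare} and \eqref{barrier}, we get $d(h,h')\le c\,\eps^{1/5}\beta$ on the whole half annulus. It follows that
\[|a-a^j|\le c\big(\eps^{1/5}/x+r_{j-1}/x^2\big)\qquad\text{for }\ \Lambda^{-1}\le x/r_j\le\Lambda.\]
The integral of this bound is $O(\eps^{1/5}\log\Lambda)$. On the rest of $[x_{j-1},x_j]$, both $|a|$ and $|a^j|$ have integral $O(\Lambda^{-1/2})$ by \eqref{C0}. This proves \eqref{L1}.

The transports of two unitary systems differ by at most the $L^1$ distance of their coefficients. On $[x_{j-1},x_j]$ we have $g_{j-1}=1+O(\eps^{1/2})$. Both $\partial_xg_{j-1}$ and the remainder in \eqref{split} have integral $O(\eps^{1/2})$ there. So, up to $O(\eps^{1/6})$, the transport of \eqref{bdry} over this interval is that of the coefficient $\I(a^j+\tau\varphi^j+\tau u_{\le j-1})$. Up to $O(\eps^{1/4})$, the latter transport is
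\[e^{\I\tau u_{\le j}x_j}\,x_j^{\I\tau A_j/2\pi}\cdot C_\tau(\ell_ju^j,A_{j-1})\cdot x_{j-1}^{-\I\tau A_{j-1}/2\pi}\,e^{-\I\tau u_{\le j-1}x_{j-1}} .\]
In the product over $j$, the adjacent outer factors cancel. The factors at $x_0$ and $x_m$ are those removed in the definition of $C_\tau(u,A)$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{sec42}

For $\tau=0$, the factors in Proposition \ref{factor} do not depend on the $\ell_j$, by \eqref{scale}. This proves the second assertion.

Now let $K=\U(n)$ and take the chain in the theorem. By Lemma \ref{sym},
\[C_0(\bu,A)=C^{(2)}C^{(3)}\cdots C^{(n)},\qquad C^{(k)}=C_0(E_k,A^{(k)})\in\U(k)\subset\U(n).\]
Put $W(A)=\nu_0(\bu,A)$. Let us check the three conditions of Theorem \ref{thmAM}.

By Proposition \ref{stokes}, $\Ad_{C^{(k)}}e^{A^{(k)}}=SS^\dagger$, where $S$ is block lower triangular with upper left block $e^{A^{(k-1)}/2}$. So the corner of this matrix is $e^{A^{(k-1)}}$. By descending induction,
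\begin{equation}\label{corners}
W(A)^{(k)}=\Ad_{C^{(2)}\cdots C^{(k)}}\,e^{A^{(k)}} .
\end{equation}
This gives (a).

A Thimm rotation maps $A\in\Herm_0(n)$ to $A'=\Ad_{v_1\cdots v_{n-1}}A$, where $v_k\in\U(k)$ acts by phases on the eigenlines of $A^{(k)}$. Then $A'^{(k)}=\Ad_{v_1\cdots v_{k-1}}A^{(k)}$. The $\U(k-1)$-equivariance of $C^{(k)}$ gives
\begin{equation}\label{thimm}
W(A')=\Ad_{v_1C^{(2)}v_2C^{(3)}\cdots v_{n-1}C^{(n)}}\,e^A .
\end{equation}
If only $v_k$ is nontrivial, then $W(A')$ is the conjugate of $W(A)$ by $\Ad_{C^{(2)}\cdots C^{(k)}}v_k$. By \eqref{corners}, this matrix acts by the same phases on the eigenlines of $W(A)^{(k)}$. This gives (b).

Let $A\in\Sym_0(n)$. By \eqref{reflect} and (a), the matrix $(W(tA)-1)/t$ lies in $\Sym_0(n)$ for all $t>0$. It tends to $A$ as $t\to0$, since $C_0(\bu,0)=1$. Adding scalars preserves the components of $\Sym_0(n)$, so (c) holds.

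Hence $\nu_0(\bu)=\Gamma_{AM}$. The last formula of the theorem follows by writing
\[u=u_1\cdot1+\sum_{k=2}^n(u_k-u_{k-1})(E_k+\dots+E_n). \tag*{\qed}\]

\section{The explicit connection matrices}\label{sec5}

Section \ref{sec51} proves Theorem \ref{main3}. The idea is to keep $h$ fixed and to treat the coefficient of $\varphi$ in \eqref{bdry} as a spectral parameter. The monodromy relation then gives the moduli of the transmission coefficients, and analyticity gives their phases. Section \ref{sec52} proves Corollary \ref{main4}.

\subsection{Proof of Theorem \ref{main3}}\label{sec51}

By continuity we may assume that $|\tau|<1$. Let $u=E_n$, and denote by
\[\lambda_1<\mu_1<\lambda_2<\dots<\mu_{n-1}<\lambda_n\]
the eigenvalues of $A$ and $A^{(n-1)}$. By the $\U(n-1)$-equivariance, we may assume that $A^{(n-1)}=\diag(\mu_i)$ and $A_{in}>0$ for $i<n$. Then $a=-\bar a$ by the proof of Lemma \ref{sym}, so $\I a$ is real and skew-symmetric. In particular $\det C_\tau(E_n,A)=1$.

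For a function $\psi$ on $(0,\infty)$ and $1\le k\le n-1$, put
\[\Sigma_k[\psi]=\sum_{i\le k<j}\psi(\lambda_j-\mu_i)+\sum_{j\le k<i}\psi(\mu_i-\lambda_j)-\sum_{j\le k<j'}\psi(\lambda_{j'}-\lambda_j)-\sum_{i\le k<i'}\psi(\mu_{i'}-\mu_i).\]
Note that $\Sigma_k$ vanishes on constants. Extend $\psi$ as an odd function, and put $f_\psi(t)=\sum_j\psi(t-\lambda_j)-\sum_i\psi(t-\mu_i)$. Then
\begin{equation}\label{telescope}
\Sigma_k[\psi]=\sum_{j\le k}\big(f_\psi(\lambda_j)-f_\psi(\mu_j)\big),
\end{equation}
because on the right hand side the terms with both indices at most $k$ cancel.

For $x\ge0$, the matrix $A+2\pi xE_n$ has simple eigenvalues $t_1(x)<\dots<t_n(x)$. For $j<n$, the function $t_j$ increases from $\lambda_j$ to $\mu_j$. There is an orthogonal eigenframe $V(x)$, smooth on $[0,\infty]$ (with the coordinate $1/x$ at infinity), such that $V(\infty)=1$.

\vspace{2mm}\noindent
{\bf Step 1. The moduli of the minors.} For $p\in\mathbb R$, put $q=\sqrt{p^2+1-\tau^2}>|p|$. The triples $(u,A,\tau)$ and $(qu,qA,p/q)$ give the same equation \eqref{hitchin}. Therefore $C(p):=C_{p/q}(qu,qA)$ is the regularized transport of
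\begin{equation}\label{spectral}
\frac{dF}{dx}=\I\big(a(x)+p\,\varphi(x)\big)F,
\end{equation}
in which $a$ does not depend on $p$. Put $M(p)=C(p)V(0)$, and let $D_k(p)$ be its leading principal minor of size $k\le n-1$.

By Proposition \ref{stokes}, the columns of $M(p)$ are eigenvectors of a Hermitian matrix with the eigenvalues $l_j=e^{q\lambda_j}$ and the corner $\diag(m_i)$, where $m_i=e^{q\mu_i}$. Let $w_i$, $i<n$, be the entries of its last column. The eigenvector equation and the characteristic polynomial give
\[M_{ij}=\frac{w_iM_{nj}}{l_j-m_i},\qquad
|M_{nj}|^2=\frac{\prod_i(l_j-m_i)}{\prod_{j'\ne j}(l_j-l_{j'})},\qquad
|w_i|^2=-\frac{\prod_j(m_i-l_j)}{\prod_{i'\ne i}(m_i-m_{i'})}.\]
By Cauchy's determinant formula,
\[|D_k|^2=\frac{\prod_{i\le k<j}(l_j-m_i)\prod_{j\le k<i}(m_i-l_j)}{\prod_{j\le k<j'}(l_{j'}-l_j)\prod_{i\le k<i'}(m_{i'}-m_i)} .\]
Let us pull the larger term out of each difference. These terms cancel, and we obtain
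\begin{equation}\label{modulus}
\log|D_k(p)|=\tfrac12\Sigma_k\big[x\mapsto\log(1-e^{-qx})\big].
\end{equation}

\noindent
{\bf Step 2. The analytic continuation in $p$.} Let $I_j$ be the primitive of $t_j/2\pi x$ such that $I_j-\frac{\lambda_j}{2\pi}\log x\to0$ as $x\to0$. Put
\[Z_j=\lim_{x\to\infty}\Big(I_j(x)-\delta_{jn}x-\frac{A_{jj}}{2\pi}\log x\Big),\qquad I=\diag(I_j),\qquad Z=\diag(Z_j).\]
For $j<n$, an integration by parts gives $2\pi Z_j=-\int_{\lambda_j}^{\mu_j}\log x\,dt$, where $2\pi x=\prod(t-\lambda_{j'})/\prod(t-\mu_i)$. For $\psi(x)=\frac x{2\pi}(\log\frac x{2\pi}-1)$, the integrand $\log x$ equals $2\pi f_\psi'(t)$. So by \eqref{telescope},
\begin{equation}\label{period}
Z_1+\dots+Z_k=\Sigma_k\Big[x\mapsto\frac x{2\pi}\Big(\log\frac x{2\pi}-1\Big)\Big].
\end{equation}
The substitution $F\,V(0)=Ve^{\I pI}T$ turns \eqref{spectral} into
\[\frac{dT}{dx}=e^{-\I pI}\,b\,e^{\I pI}\,T,\qquad T(0)=1,\qquad b=\I V^{-1}aV-V^{-1}\frac{dV}{dx}.\]
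Here $b$ is integrable, real and skew-symmetric. We have $M(p)=e^{\I pZ}T(\infty)$. Thus
\[D_k(p)=e^{\I p(Z_1+\dots+Z_k)}T_k(p),\]
where $T_k(p)$ is the leading principal minor of $T(\infty)$.

Let us expand $T_k$ in the Dyson series of the $k$-th exterior power. For a subset $J$ with $k$ elements, put $I_J=\sum_{j\in J}I_j$, and let $J_0=\{1,\dots,k\}$. The term of order $L$ is a sum of integrals
\[\int_{0<x_1<\dots<x_L}b_{J_0J_{L-1}}(x_L)\cdots b_{J_1J_0}(x_1)\,e^{\I p\Psi}\,dx_1\cdots dx_L,\qquad
\Psi=\sum_{l=1}^{L-1}\big(I_{J_l}-I_{J_0}\big)\Big|_{x_l}^{x_{l+1}} .\]
Since $t_1,\dots,t_k$ are the lowest eigenvalues, $\Psi\ge0$. So the series converges uniformly for $\im p\ge0$, and $T_k$ is holomorphic in the upper half plane and continuous up to the real axis.

The diagonal of $b$ vanishes, so only the terms with $J_1\ne J_0$ occur for $L\ge1$. For these terms $\partial\Psi/\partial x_1\neq0$. Approximate the amplitude in $L^1$ by test functions, and integrate by parts in $x_1$. We find that $T_k(p)\to1$ as $|p|\to\infty$ in the closed upper half plane.

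\vspace{2mm}\noindent
{\bf Step 3. The absence of zeros.} Let us deform $A$ to a diagonal matrix. For $s\in[0,1]$, multiply the off-diagonal entries by $s$, and add $(1-s)c$ to $A_{nn}$, where $A_{nn}+c>\mu_{n-1}$. The eigenvalues $t_j(x)$ remain simple for all $s$ and all $x\ge0$. The frame $V$ depends smoothly on $(s,x)\in[0,1]\times[0,\infty]$. Hence $b\in L^1$ depends continuously on $s$, and the convergence $T_k\to1$ is uniform in $s$.

For $s>0$, the function $T_k$ has no real zeros by \eqref{modulus}. For $s=0$ we have $b=0$ and $T_k=1$. By the argument principle, $T_k$ has no zeros in the upper half plane for any $s$.

Therefore $\log T_k$ is holomorphic there and vanishes at infinity. On the real axis, its imaginary part is the Hilbert transform of its real part:
\[\arg T_k(\tau)=\frac1\pi\,\mathrm{p.v.}\!\int_{-\infty}^\infty\frac{\log|D_k(p)|}{\tau-p}\,dp .\]
At $p=\tau$ we have $q=1$ and $C(\tau)=C_\tau(E_n,A)$. Combining \eqref{modulus}, \eqref{period}, \eqref{theta} and \eqref{telescope}, we get
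\begin{equation}\label{phase}
\arg D_k(\tau)=\Sigma_k[\vartheta_\tau]=\sum_{j\le k}\big(f(\lambda_j)-f(\mu_j)\big).
\end{equation}

\noindent
{\bf Step 4. From the minors to the matrix.} Put $M_\tau=C_\tau(E_n,A)V(0)$ and $M^-_\tau=C^-_\tau(E_n,A)V(0)$. The matrices $\nu_\tau(E_n,A)$ and $\nu_0(E_n,A)$ have the same diagonal corner and the same simple spectrum. Hence
\[M_\tau=e^{\I\alpha}M_0\,e^{\I\gamma}\]
for real diagonal matrices $\alpha,\gamma$ with $\alpha_n=0$. The Stokes matrix $S$ is the Cholesky factor of $\nu_\tau(E_n,A)$, so the Stokes matrices for $\tau$ and $0$ are conjugate by $e^{\I\alpha}$. Since $C^-=S^{-1}Ce^{A/2}$, we also have $M^-_\tau=e^{\I\alpha}M^-_0e^{\I\gamma}$.

Let us compare \eqref{phase} for $\tau$ and for $0$. Using also $\det C_\tau=1$ and $\sum_jf(\lambda_j)=\sum_if(\mu_i)$, we find, modulo $2\pi$,
\[\alpha_j+\gamma_j=f(\lambda_j)-f(\mu_j)\quad(j<n),\qquad \gamma_n=f(\lambda_n).\]
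By \eqref{reflect}, the same argument for $(-A,-\tau)$ computes the minors of $M^-_\tau$. The order of the eigenvalues is now reversed, so $\lambda_j$ is paired with $\mu_{j-1}$. Since $\vartheta_{-\tau}(-x)=\vartheta_\tau(x)$, the result is
\[\alpha_{j-1}+\gamma_j=f(\lambda_j)-f(\mu_{j-1})\quad(j>1).\]
By descending induction, $\gamma_j=f(\lambda_j)$ and $\alpha_i=-f(\mu_i)$. This is \eqref{explicit}.

It remains to identify $C_0$. For $t>0$ the matrix $\nu_0(E_n,tA)$ is real, and the columns of $C_0(E_n,tA)V_A$ are its eigenvectors. By strict interlacing, the entries in the last column of the first matrix and in the last row of the second matrix never vanish. They are positive for small $t$, since $C_0(E_n,0)=1$. So they are positive for $t=1$, that is, $C_0(E_n,A)V_A=V_W$. \qed

\subsection{Proof of Corollary \ref{main4}}\label{sec52}

By Proposition \ref{factor}, up to $O(\eps^{1/6})$ the matrix $C_\tau(u,A)$ is the ordered product, over $k=2,\dots,n$, of the matrices $C_\tau((u_k-u_{k-1})E_k,A^{(k)})\in\U(k)$. By \eqref{scale} and Theorem \ref{main3},
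\[C_\tau\big((u_k-u_{k-1})E_k,A^{(k)}\big)=e^{-\I f_k(A^{(k-1)})}\,C^{(k)}\,e^{\I f_k(A^{(k)})}.\]
So the product is $v_1C^{(2)}v_2\cdots v_{n-1}C^{(n)}e^{\I f_n(A)}$, where $v_k=e^{\I(f_k-f_{k+1})(A^{(k)})}$. The last factor commutes with $e^A$, and \eqref{thimm} finishes the proof. \qed

\subsection{Example: the $2$ by $2$ case}

Let $u=\diag(0,1)$, and let $A\in\Herm_0(2)$ have the eigenvalues $\lambda_1<\lambda_2$ and the entry $A_{11}=\mu$. No limit is needed in this case. The matrix $W=\nu_\tau(u,A)$ has the entries $W_{11}=e^\mu$, $W_{22}=e^{\lambda_1}+e^{\lambda_2}-e^\mu$ and
\[W_{12}=\frac{A_{12}}{|A_{12}|}\ e^{\I\vartheta_\tau(\lambda_2-\mu)-\I\vartheta_\tau(\mu-\lambda_1)}\ \sqrt{(e^{\lambda_2}-e^\mu)(e^\mu-e^{\lambda_1})}.\]
For $\tau=0$ this is the formula of \cite{AM}. For $\tau=1$ it is the classical expression by gamma functions.

\end{document}
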